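# An Ihara lemma in half-integral weight, and the partition congruences with cube-free modulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every congruence $p(An+B)\equiv0\pmod\ell$ with $\ell$ prime and $A$ cube-free is a special case of one of Ramanujan's three congruences. This answers the question of Ahlgren, Beckwith and Raum about the moduli $\ell Q$ and $\ell Q^2$. The main step shows that a half-integral weight form modulo $\ell$ that is annihilated by a single operator $U_Q-cV_Q$, with $Q$ prime to $\ell$ and the level, is supported on finitely many square classes. The same result removes the congruence hypotheses from Wiles's theorem on class numbers of imaginary quadratic fields, and gives an analogue for real quadratic fields.

## 1. Results

### Partitions

Ramanujan proved that $p(\ell n+B)\equiv0\pmod\ell$ for $\ell=5,7,11$ and $24B\equiv1\pmod\ell$. The following was known about congruences
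$$p(An+B)\equiv0\pmod\ell\quad\text{for all }n.\tag{1}$$

- For every prime $\ell\ge5$ there are infinitely many with $A=\ell Q^4$ (Ono [O1]) and with $A=\ell Q^3$ (Ahlgren–Allen–Tang [AAT]), where $Q$ is prime. An example is Atkin's $p(11^3\cdot13n+237)\equiv0\pmod{13}$.
- For $A=\ell$ there are only Ramanujan's (Kiming–Olsson [KO], Ahlgren–Boylan [AB]).
- Any congruence (1) has $\ell\ge5$, $\ell\mid A$ and $\left(\frac{1-24B}{\ell}\right)\ne1$ (Radu [R1, R2]).

Ahlgren, Beckwith and Raum [ABR] asked about the moduli $\ell Q$ and $\ell Q^2$, and expected that these give nothing new. For fixed $\ell$ they proved that the primes $Q$ giving a new congruence of modulus $\ell Q$ have density zero, unless an exceptional alternative holds. They excluded that alternative for $17\le\ell<10^4$. They also excluded finite ranges of pairs $(\ell,Q)$ by computer. Wang's recent work [Wa] treats the moduli $m\ell$ in weights $1/2$ and $3/2$, with $m$ fixed and $\ell$ large. To my knowledge, the question of [ABR] was open for every $\ell\ge5$.

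**Theorem A.** *Let $\ell$ be prime, and suppose $A$ is not divisible by the cube of any prime $\ge5$. If (1) holds, then $\ell\in\{5,7,11\}$, $\ell\mid A$ and $24B\equiv1\pmod\ell$.*

By [AAT], the hypothesis on $A$ cannot be dropped for any $\ell\ge5$.

### Forms of half-integral weight

From now on $\ell\ge5$. Fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$. For $4\mid N$, $\ell\nmid N$ and $\kappa\in\frac12\mathbb Z$, let $M_\kappa(N)\subset\overline{\mathbb F}_\ell[[q]]$ be the space of reductions of $\ell$-integral holomorphic modular forms of weight $\kappa$ on $\Gamma_1(N)$. For $f=\sum a(n)q^n$ put
$$f|U_m=\sum a(mn)q^n,\qquad f|V_m=\sum a(n)q^{mn},\qquad \Theta f=\sum na(n)q^n.$$

Call $f$ **degenerate** if the $n>0$ with $a(n)\neq0$ lie in finitely many classes of $\mathbb Q^\times/\mathbb Q^{\times2}$. A **basic class** at an odd prime $Q$ is either a residue class $b\bmod Q$ with $Q\nmid b$, or a residue class $b\bmod Q^2$ with $Q\mid b$.

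**Theorem B.** *Let $\kappa\in\frac12+\mathbb Z$, and let $f=\sum a(n)q^n\in M_\kappa(N)$ be nondegenerate.*

1. *There is no prime $Q\nmid N\ell$ and no $f_1\in M_\kappa(N)$ with $f|U_Q=f_1|V_Q$.*
2. *If $C_1,\dots,C_m$ are basic classes at distinct primes not dividing $N\ell$, then $\sum_{n\in C_1\cap\dots\cap C_m}a(n)q^n$ is nondegenerate.*

Earlier results of type (2) exclude finitely many $\ell$ (Ono–Skinner [OS]), or exclude the primes $Q$ at which $f$ has an exceptional Hecke eigenvalue (Bruinier [Br]).

### Class numbers

Let $S_+,S_-,S_0$ be disjoint finite sets of odd primes. A quadratic field *has type $S$* if it is split at $S_+$, inert at $S_-$ and ramified at $S_0$. Wiles [Wi] proved that there is an imaginary quadratic field of type $S$ with class number prime to $\ell$, provided that:

- no prime of $S_-$ is both $1\bmod\ell$ and $-1\bmod4$;
- no prime of $S_+$ is $-1\bmod\ell$;
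- no prime of $S_0$ is $1\bmod\ell$.

Beckwith, Raum and Richter [BRR] removed the hypothesis when $S_-=S_0=\emptyset$. For real quadratic fields, Ono [O2] and Byeon [By] proved indivisibility without arbitrary local conditions.

**Theorem C.** *Let $\ell\ge5$ be prime, and let $S_+,S_-,S_0$ be any disjoint finite sets of odd primes.*

1. *Infinitely many imaginary quadratic fields of type $S$ have class number prime to $\ell$.*
2. *If $\ell\notin S_-\cup S_0$, the same holds for real quadratic fields.*

### Method

Chen, Chen and Garvan [CCG, §5] observe that an operator $U_Q-cV_Q$ annihilates unary theta series. They use this to remove the shadow of a mock theta function, multiply by an eta quotient to reach integral weight, and then work with $U$-operators and Atkin–Lehner involutions.

Theorem B(1) is a converse to their observation modulo $\ell$, and we also prove it in integral weight. If $U_Q-cV_Q$ kills $f$, then $T_Q$ kills the products of $f$ with many theta series. When $f$ is nondegenerate, a count with Taylor–Wiles primes [TW] shows that these products are too numerous to lie on the hypersurface $T_Q=0$ in a deformation space.

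Products with theta series were also used in [BGS]. The use of representations of $\mathrm{SL}_2(\mathbb F_Q)$ follows Raum [Ra]. Versions of Lemma 2(a) below appear in [Br, ABR].

## 2. Preliminaries

In §§2–5 we assume $8\mid N$ and $\kappa\ge5/2$. This loses nothing, since we may double $N$ and multiply by $E_{\ell-1}\equiv1$. We use three standard facts. The first and third hold in every weight.

**(S1)** Restricting the expansion of $f\in M_\kappa(N)$ to a residue class modulo $m$, where $\ell\nmid m$, gives an element of $M_\kappa(Nm^2)$. This operation preserves reductions of cusp forms. Also $\Theta f\in M_{\kappa+\ell+1}(N)$, by the Rankin–Cohen bracket with $E_{\ell-1}$.

**(S2)** Let $Q\nmid N\ell$ be prime. Let $\mathcal M\subset\overline{\mathbb F}_\ell[[q^{1/Q}]]$ consist of the reductions of forms of weight $\kappa$ on $\Gamma_1(N)\cap\Gamma(Q)$. The slash action of $\Gamma_1(N)$, with the theta multiplier, induces a right action of $\mathsf G=\mathrm{SL}_2(\mathbb F_Q)$ on $\mathcal M$, and $\mathcal M^{\mathsf G}=M_\kappa(N)$.

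This follows from the $q$-expansion principle [DR, VII.3]. Put $\theta=\sum_{x\in\mathbb Z}q^{x^2}$. Division by $\theta^{2\kappa}$ identifies each space of forms with the Riemann–Roch space of the cuspidal divisor $2\kappa\operatorname{div}\theta$, on a modular curve with good reduction at $\ell$. Since $\kappa>2$, these spaces commute with reduction.

**(S3)** If $g\in M_\kappa(N)$ is a power series in $q^p$ for a prime $p\nmid N\ell$, then $g$ is constant. In integral weight this is the mod $\ell$ Atkin–Lehner lemma of Katz and Mazur; see [OR]. In half-integral weight, apply it to $g^2$.

**Lemma 1.** *If $f\in M_\kappa(N)$ is degenerate and $a(n_0)\ne0$ with $n_0>0$, then $v_p(n_0)$ is even for every prime $p\nmid N\ell$.*

*Proof.* Let the integers $t_i$ represent the other square classes in the support of $f$. Choose distinct primes $p_i\nmid N\ell n_0t_i$ with $\left(\frac{n_0t_i}{p_i}\right)=-1$. The restriction of $f$ to $n\equiv n_0\pmod{\prod p_i}$ is nonconstant, and its positive exponents lie in the square class of $n_0$. If $v_p(n_0)$ were odd, this restriction would be a series in $q^p$ of level prime to $p$, contrary to (S3). ∎

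## 3. The operators $U_Q$ and $V_Q$

Let $\kappa\in\frac12+\mathbb Z$, let $Q\nmid N\ell$ be prime, and put $\chi=\left(\frac{\cdot}{Q}\right)$. In $\mathsf G$, let $\mathsf B$ be the lower triangular subgroup, $\mathsf U$ the upper unipotent subgroup, and $w$ the Weyl element. For $b\bmod Q$, let $e_b$ be the idempotent in the group algebra of $\mathsf U$ that selects the terms $q^{n/Q}$ with $n\equiv b\pmod Q$.

Write $f^\flat(z)=f(z/Q)$. For $f\in M_\kappa(N)$, the theta multiplier shows that $\mathsf B$ acts on $f^\flat$ by $\chi(d)$, where $d$ is the lower right entry. Moreover
$$f^\flat e_0=f|U_Q,\qquad f^\flat w=(\iota f)|V_Q,\tag{2}$$
where $\iota$ is a nonzero scalar times a diamond operator, and hence an automorphism of $M_\kappa(N)$. For the second formula, lift $w$ to $\gamma=\left(\begin{smallmatrix}Qa&b\\c&Qd\end{smallmatrix}\right)\in\Gamma_1(N)$. Then $\gamma z/Q=\gamma'(Qz)$ with $\gamma'=\left(\begin{smallmatrix}a&b\\c&Q^2d\end{smallmatrix}\right)\in\Gamma_0(N)$.

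For $\mu\in\{1,\chi\}$, let $I(\mu)$ be the $\mathsf G$-module induced from the character $\mu$ of $\mathsf B$, with canonical generator $v$. Every $ve_b$ is nonzero, and $ve_0,vw$ form a basis of $I(\mu)^{\mathsf U}$. The following hold in characteristic $0$ and in odd characteristic different from $Q$ [Bo].

**(G1)** $I(\chi)=W_+\oplus W_-$, where $W_\pm$ is irreducible. The space $W_\pm e_b$ is one-dimensional if $b=0$ or $\chi(b)=\pm1$, and is zero otherwise.

**(G2)** $I(1)$ is the permutation module on $\mathbb P^1(\mathbb F_Q)$. For every $b$, the submodule generated by $ve_b$ contains all functions with sum zero.

For $b=0$, (G2) follows by taking differences of translates. For $b\ne0$, it holds because the sum-zero module is either irreducible or a nonsplit extension of an irreducible module by the constants.

**Lemma 2.** *Let $f\in M_\kappa(N)$.*

*(a) If the coefficients of $f$ vanish on a basic class at $Q$, then $f|U_Q\in M_\kappa(N)|V_Q$.*

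*(b) If $f|U_Q\in M_\kappa(N)|V_Q$, then $f=f_++f_-$ with $f_\pm\in M_\kappa(N)$, where the $n$th coefficient of $f_\pm$ vanishes whenever $\chi(n)=\mp1$ or $Q\parallel n$.*

*Proof.* Write $v=v_++v_-$ in $I(\chi)$. By (G1), $v_\pm e_0=c_\pm v_\pm w$ for some scalars $c_\pm$. We have $c_+\ne c_-$, because $ve_0$ and $vw$ are independent. Let $\phi_\pm$ be the image of $v_\pm$ under the homomorphism $I(\chi)\to\mathcal M$ sending $v$ to $f^\flat$. Then
$$f^\flat=\phi_++\phi_-,\qquad f|U_Q=(c_+\phi_++c_-\phi_-)w.\tag{3}$$

(a) Suppose the class is $b\bmod Q$ with $Q\nmid b$. The homomorphism kills $ve_b$, and hence kills $W_{\chi(b)}$. By (3), $f|U_Q$ is a multiple of $f^\flat w$, and (2) applies.

Suppose the class is $Qb\bmod Q^2$. The form $F=f|U_Q$ has character $\chi$ on $\Gamma_1(N)\cap\Gamma_0(Q)$, so $F^\flat\in\mathcal M$ is fixed by $\mathsf B$. We have $F^\flat e_b=0$. By (G2), $F^\flat$ is fixed by $\mathsf G$, so it lies in $M_\kappa(N)$ by (S2). Finally $F=F^\flat|V_Q$.

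(b) By (2), $f|U_Q=f_2^\flat w$ for some $f_2\in M_\kappa(N)$. Solving the two equations (3) gives $\phi_\pm=f_\pm^\flat$, where $f_\pm$ are linear combinations of $f$ and $f_2$. The vanishing for $\chi(n)=\mp1$ follows from (G1). The vanishing for $Q\parallel n$ holds because $f_\pm|U_Q=c_\pm f_\pm^\flat w$ is a series in $q^Q$. ∎

## 4. The main proposition

**Proposition 3.** *Let $\kappa=\lambda+\frac12$, let $f=\sum a(n)q^n\in M_\kappa(N)$, let $Q\nmid N\ell$ be prime, and let $\varepsilon=\pm1$. Suppose that*
$$a(n)=0\quad\text{whenever }\left(\tfrac nQ\right)=\varepsilon\text{ or }Q\parallel n.\tag{4}$$
*Then $f$ is degenerate.*

Assume for a contradiction that $f$ is nondegenerate. Choose $t>0$ prime to $\ell Q$ with $\left(\frac{-t}Q\right)=\varepsilon$, and replace $N$ by $Nt$. Let $\tilde f$ be a lift of $f$ to characteristic zero.

We work over the ring of integers $\mathcal O$ of a finite extension of $\mathbb Q_\ell$, with residue field $\mathbb F$. It is chosen large enough for the objects of Steps 1 and 2, and is then fixed. We write $G_K$ for the absolute Galois group of a field $K$, and $G_p\subset G_{\mathbb Q}$ for a decomposition group at $p$.

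### Step 1. A field that controls $f$

*There is a finite Galois extension $L/\mathbb Q$, containing $\zeta_{N\ell}$, such that every prime $p$ split completely in $L$ satisfies*
$$a(p^2n)+\left(\tfrac np\right)a(n)+a(n/p^2)=2a(n)\quad\text{for all }n.\tag{5}$$

Write $\tilde f$ as a finite sum of eigenforms for the operators $T_{p^2}$ with $p\equiv1\pmod N$. These eigenforms have bounded denominators. For the cuspidal ones, Shimura's correspondence [Sh] and Deligne's theorem express the eigenvalues as traces of Frobenius in two-dimensional $\ell$-adic representations. The same is true of the Eisenstein eigenvalue $1+p^{2\lambda-1}$.

Choose $L$ so that all these representations are trivial on $G_L$ modulo a sufficiently high power of $\ell$. Then $f|T_{p^2}=2f$ for every $p$ split in $L$. Since $p\equiv1\pmod{N\ell}$, this is (5).

### Step 2. A residual representation that is irreducible on $G_L$

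This is the only step that uses nondegeneracy. Choose $n_0$ with $a(n_0)\neq0$ and $\sqrt{n_0}\notin L$. Choose a prime $p_0\ne Q$, split completely in $L$, with $\left(\frac{n_0}{p_0}\right)=-1$. Let $\psi$ be an odd Dirichlet character modulo $p_0$, and put
$$f_0=\sum_{(n/p_0)=-1}a(n)q^n,\qquad h=\sum_{x\ge1}x\psi(x)q^{tx^2},\qquad g=f_0h.$$

The coefficients of $f_0$ satisfy (4) and (5). The series $g$ is nonzero, since both factors are. It is the reduction of the cusp form $\tilde g=\tilde f_0h$, of weight $k=\lambda+2$ on $\Gamma_1(N_1)$, where $N_1=Np_0^2$. The character of $\tilde g$ at $p_0$ is $\psi$.

Apply §3 in characteristic zero, with $p_0$ in place of $Q$, and consider translates by $\mathrm{SL}_2(\mathbb F_{p_0})$.

- The form $\tilde f_0^\flat$ lies in the image of $W_-$. Its translates therefore involve only exponents $n/p_0$ with $\left(\frac n{p_0}\right)\in\{0,-1\}$.
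- The form $h^\flat$ lies in the span of the series $\sum_{x\in\mathbb Z,\ x\equiv i\,(p_0)}xq^{tx^2/p_0}$ with $p_0\nmid i$. By the theta transformation formula, this span is stable under $\Gamma_1(N)$. It is the odd Weil representation of $\mathrm{SL}_2(\mathbb F_{p_0})$.

Since $p_0\equiv1\pmod{4t}$, the number $-t$ is a square modulo $p_0$. Hence no translate of $\tilde g^\flat$ has a term with integral exponent. In other words, $\tilde g^\flat$ generates a cuspidal representation of $\mathrm{SL}_2(\mathbb F_{p_0})$. So every automorphic representation that contributes to $\tilde g$ is supercuspidal of depth zero at $p_0$.

Choose a maximal ideal $\mathfrak m$ of the Hecke algebra away from $N_1\ell$, including diamond operators, for which the component $g_{\mathfrak m}$ is nonzero. Let $\bar\rho:G_{\mathbb Q}\to\mathrm{GL}_2(\mathbb F)$ be the associated odd representation.

By local-global compatibility [Ca], $\bar\rho|_{G_{p_0}}$ is the reduction of a representation induced from a tame character of the unramified quadratic extension. The ratio of its two inertial characters is nontrivial, of order dividing $p_0+1$. Since $p_0+1\equiv2\pmod\ell$, this ratio remains nontrivial modulo $\ell$. Therefore
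$$D:=\bar\rho(G_{p_0})\ \text{ is absolutely irreducible and has order prime to }\ell.$$

Put $L_\nu=L(\zeta_{\ell^\nu})$. We have $G_{p_0}\subset G_L$, and $L_\nu/L$ is Galois of $\ell$-power degree. Hence
$$D\subset\bar\rho(G_{L_\nu})\quad\text{for every }\nu\ge1.\tag{6}$$

### Step 3. Taylor–Wiles primes that split in $L$

Let $\Sigma$ be the set of primes dividing $N_1\ell Q$. Let $G_\Sigma$ be the Galois group of the maximal extension of $\mathbb Q$ unramified outside $\Sigma$ and $\infty$. Put $Z=\mathrm{ad}^0\bar\rho(1)$ and $r=\dim H^1(G_\Sigma,Z)$.

*For every $\nu$ there is a product $P$ of $r$ distinct primes outside $\Sigma$ such that:*

- *each $p\mid P$ splits completely in $L_\nu$, and $\bar\rho(\mathrm{Frob}_p)$ has distinct eigenvalues $\alpha_p,\beta_p$;*
- *the map $H^1(G_\Sigma,Z)\to\bigoplus_{p\mid P}H^1(G_p,Z)$ is injective.*

Let $E$ be the field cut out by $\mathrm{ad}^0\bar\rho$, with $\zeta_\ell$ adjoined. We first check that $H^1(\mathrm{Gal}(E/\mathbb Q),Z)=0$. This is clear if the projective image of $\bar\rho$ has order prime to $\ell$. Otherwise, by Dickson's classification, that image is $\mathrm{PSL}_2$ or $\mathrm{PGL}_2$ of a finite field, and its abelianization has order at most $2<\ell-1$. Then some central element of $\mathrm{Gal}(E/\mathbb Q)$ acts on $Z$ by a scalar different from $1$, which gives the vanishing.

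Let $c$ be a cocycle representing a nonzero class. Then $c|_{G_E}$ is a nonzero equivariant homomorphism. If it vanished on $G_{EL_\nu}$, its image would be fixed by $G_{L_\nu}$, because $[G_{L_\nu},G_E]\subset G_{EL_\nu}$. This is impossible by (6). So there is $\tau\in G_{EL_\nu}$ with $c(\tau)\ne0$.

By Burnside's theorem, $D$ spans the matrix algebra. Choose $\sigma\in G_{L_\nu}$ with $\bar\rho(\sigma)\in D$ and $\operatorname{tr}(c(\tau)\bar\rho(\sigma))\ne0$. The matrix $\bar\rho(\sigma)$ is semisimple, and it is not scalar because $c(\tau)$ has trace zero.

The functional $z\mapsto\operatorname{tr}(z\bar\rho(\sigma))$ kills $(\sigma-1)Z$. It is nonzero on at least one of $c(\sigma)$ and $c(\tau\sigma)=c(\tau)+c(\sigma)$. Chebotarev's theorem now gives infinitely many primes of the required kind at which $c$ is locally nontrivial. Repeating this $r$ times proves the claim.

### Step 4. The kernel of $T_Q$ contains a free module

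Fix $\nu$ and $P$ as in Step 3. Write $(\mathbb Z/P)^\times=H\times\Delta$, where $\Delta$ is the Sylow $\ell$-subgroup. Let $\Gamma_P\subset\Gamma_1(N_1)\cap\Gamma_0(P)$ be the subgroup defined by $d\bmod P\in H$. Put
$$\mathcal S_P=S_k(\Gamma_P,\mathcal O)_{\mathfrak m}\otimes\mathbb F,\qquad Y_P=\ker(T_Q:\mathcal S_P\to\mathcal S_P).$$
Here we localize using the Hecke operators away from $N_1\ell P$. The group $\Delta$ acts by diamond operators.

By descent and base change for Katz modular forms [Ka], $\mathcal S_P^\Delta$ is the reduction of $S_k(\Gamma_1(N_1)\cap\Gamma_0(P),\mathcal O)_{\mathfrak m}$. No form in the latter space is new at a prime $p\mid P$, since that would force $\alpha_p/\beta_p=p^{\pm1}=1$. This has two consequences:
$$\dim\mathcal S_P^\Delta=d_0:=2^r\operatorname{rank}S_k(\Gamma_1(N_1),\mathcal O)_{\mathfrak m},\ \text{ independently of }\nu;\tag{7}$$
$$\text{the eigenvalues of }U_p\text{ on }\mathcal S_P^\Delta\text{ lie in }\{\alpha_p,\beta_p\}.\tag{8}$$

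**Claim.** *$Y_P$ contains a free $\mathbb F[\Delta]$-module of rank one.*

For $P'\mid P$, let $h^{[P']}$ be the part of the sum $h$ with $(x,P')=1$. Let $h_H$ be the part with $x\bmod P\in H$. Define
$$g_P=(f_0h_H)|U_P.$$

In characteristic zero,
$$h_H=\frac1{|\Delta|}\sum_{\omega\in\widehat\Delta}\ \sum_{x\ge1}x\,\psi\omega(x)\,q^{tx^2},$$
where each $\omega$ is viewed as an even Dirichlet character modulo $P$. The product of $\tilde f_0$ with the $\omega$-term has level $N_1P^2$ and character $\omega$ at $P$. The operator $U_P$ lowers this level to $N_1P$. Thus $g_P$ is the reduction of an element of $S_k(\Gamma_P,\mathcal O)$, and
$$\sum_{\delta\in\Delta}\langle\delta\rangle g_P=(f_0h^{[P]})|U_P=:g_P^0.\tag{9}$$

*First, $g_P|T_Q=0$.* Let $Q\parallel n$. The $n$th coefficient of $g_P$ is a linear combination of the numbers $a(Pn-tx^2)$. If $Q\nmid x$, then $\left(\frac{Pn-tx^2}Q\right)=\varepsilon$. If $Q\mid x$, then $Q\parallel Pn-tx^2$. So all these numbers vanish by (4). The cusp form $g_P|T_Q$ is therefore a series in $q^Q$, and it is zero by (S3).

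*Second, $(g_P^0)_{\mathfrak m}\ne0$.* For $p\mid P$ put $\mathcal U_p=\psi(p)^{-1}U_p^2$, and let $P'\mid P/p$. Modulo $\ell$ we have $h^{[P']}=h^{[P'p]}+\psi(p)h^{[P']}|V_{p^2}$. So every power series $\phi$ satisfies
$$(\phi h^{[P']})|(\mathcal U_p-1)=(\phi h^{[P'p]})|\mathcal U_p+\big(\phi|(U_p^2-1)\big)h^{[P']}.\tag{10}$$

Put $f_0'=f_0|(U_p^2-1)$. Relation (5), applied at $p^2n$, gives $f_0'|(U_p^2-1)=0$. Relation (5) also shows that $f_0'$ has no terms with $\left(\frac np\right)=1$. Since $-t$ is a square modulo $p$, it follows that $(f_0'h^{[P'p]})|U_p=0$.

Hence (10) with $\phi=f_0'$ shows that $\mathcal U_p-1$ kills $f_0'h^{[P']}$. Applying $\mathcal U_p-1$ to (10) with $\phi=f_0$ now gives
$$(f_0h^{[P']})|(\mathcal U_p-1)^2=(f_0h^{[P'p]})|\,\mathcal U_p(\mathcal U_p-1).$$
Using this for each $p\mid P$ in turn, we obtain
$$g\Big|\prod_{p\mid P}(\mathcal U_p-1)^2=g_P^0\Big|\prod_{p\mid P}\psi(p)^{-1}U_p(\mathcal U_p-1).\tag{11}$$

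Since $p\equiv1\pmod{N\ell}$, we have $\alpha_p\beta_p=\psi(p)$. By (8), the eigenvalues of $\mathcal U_p$ on $\mathcal S_P^\Delta$ are among $(\alpha_p/\beta_p)^{\pm1}$, and these differ from $1$. Since $g_{\mathfrak m}\neq0$, the $\mathfrak m$-component of the left side of (11) is nonzero. Therefore $(g_P^0)_{\mathfrak m}\ne0$.

The norm element $\sum_\delta\delta$ lies in every nonzero ideal of $\mathbb F[\Delta]$. By (9), it does not kill $(g_P)_{\mathfrak m}\in Y_P$. So this vector has zero annihilator, which proves the claim.

### Step 5. Counting dimensions

Let $\mathbb T_P$ be the $\mathcal O$-algebra generated on $S_k(\Gamma_P,\mathcal O)_{\mathfrak m}$ by the diamond operators and the $T_p$ with $p\nmid N_1\ell P$. It is reduced and $\mathcal O$-flat. Since $\bar\rho$ is absolutely irreducible, there is the usual representation $\rho_P:G_{\mathbb Q}\to\mathrm{GL}_2(\mathbb T_P)$.

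Write the $\ell$-power order part of the diamond character as $\xi^2$, where $\xi$ also has $\ell$-power order. Put $\rho_P'=\rho_P\otimes\xi^{-1}$. This deformation of $\bar\rho$ has the following properties.

- Its determinant is a fixed $\mathcal O$-valued character, independent of $P$.
- Its specializations are crystalline at $\ell$, with Hodge–Tate weights $0,k-1$.
- It is unramified at $Q$, and the trace of $\mathrm{Frob}_Q$ is a unit times $T_Q$.
- For $p\mid P$, a generator of tame inertia has trace $\gamma_p+\gamma_p^{-1}$, where $\gamma_p$ generates the factor of $\Delta$ at $p$.

The last property holds because the level at $p$ is at most $p$, so that $\operatorname{tr}\rho_P=1+\xi^2$ on inertia at $p$.

Put $s=|\Sigma|$ and $j=4s-1$. Let $R_P$ be the universal deformation ring of $\bar\rho$ for this determinant, with ramification allowed at $\Sigma$ and at the primes dividing $P$. Let
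$$R_P^\square\cong R_P[[y_1,\dots,y_j]]$$
be the version framed at $\Sigma$. For $v\in\Sigma$, let $R_v^\square$ be the local lifting ring with fixed determinant.

**The number of generators.** Let $\mathrm{Sel}$ be the group of classes in $H^1(\mathbb Q,\mathrm{ad}^0\bar\rho)$ that are unramified outside $\Sigma$ and $P$, and locally trivial at $\Sigma$. By [K1, §3.2], $R_P^\square$ is topologically generated over $\widehat\bigotimes_{v\in\Sigma}R_v^\square$ by
$$\dim\mathrm{Sel}+\sum_{v\in\Sigma}h^0(G_v,\mathrm{ad}\,\bar\rho)-1$$
elements. The dual Selmer group vanishes by Step 3. In the Greenberg–Wiles formula, each $p\mid P$ contributes $1$ and the real place contributes $-1$. Hence
$$\dim\mathrm{Sel}=r-1-\sum_{v\in\Sigma}h^0(G_v,\mathrm{ad}^0\bar\rho).$$
So $r+s-2$ generators suffice.

**The local rings.** Let $X=Y_P^\vee[[y_1,\dots,y_j]]$, where $Y_P^\vee$ is the $\mathbb F$-linear dual. Through $\rho_P'$, the ring $R_P^\square$ maps to $\mathbb T_P[[y_1,\dots,y_j]]$ and acts on $X$. The action of $R_v^\square$ factors through the following $\mathbb F$-algebra $\bar R_v$.

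- For $v\mid N_1$, take the special fibre of the maximal reduced $\mathcal O$-flat quotient. It has dimension $3$ [Ge, Theorem 2.1.6].
- For $v=\ell$, take the special fibre of the crystalline quotient of weights $0,k-1$. It has dimension $4$ [K2, Theorem 3.3.8].
- For $v=Q$, the unramified quotient has special fibre $\mathbb F[[z_1,z_2,z_3]]$, a completed local ring of the variety of $2\times2$ matrices with given determinant. The trace of Frobenius is a nonzero element of this ring, and it kills $X$. Take the quotient by this element. It has dimension $2$.

These dimensions add up to $3s$. Thus $X$ is a module over
$$\mathcal A=\Big(\widehat{\bigotimes}_{v\in\Sigma}\bar R_v\Big)[[x_1,\dots,x_{r+s-2}]],\qquad \dim\mathcal A\le r+4s-2=r+j-1.$$
The ring $\mathcal A$ does not depend on $\nu$, and it has the same image in $\operatorname{End}X$ as $R_P^\square$. Let $\mathfrak n$ be its maximal ideal.

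**Two estimates.** Put $\Lambda=\mathbb F[\Delta][[y_1,\dots,y_j]]$, with maximal ideal $\mathfrak a$. Its action on $X$ commutes with that of $\mathcal A$.

By (7), $\dim X/\mathfrak aX=\dim Y_P^\Delta\le d_0$. Hence $\mathfrak n^{d_0}X\subset\mathfrak aX$, and $X$ is generated by $d_0$ elements over $\Lambda$. The image of $\mathcal A$ contains all the $y_i$ and all the $\gamma_p+\gamma_p^{-1}$. So $X$ is generated by $2^rd_0$ elements over $\mathcal A$. Therefore
$$\dim_{\mathbb F}X/\mathfrak a^\nu X\le2^rd_0\dim_{\mathbb F}\mathcal A/\mathfrak n^{d_0\nu}=O(\nu^{\,r+j-1}),$$
with a constant independent of $\nu$.

On the other hand, Step 4 shows that $X$ surjects onto $\Lambda$. The group $\Delta$ is a product of $r$ cyclic groups, each of order at least $\ell^\nu\ge\nu$. Therefore
$$\dim_{\mathbb F}X/\mathfrak a^\nu X\ge\dim_{\mathbb F}\Lambda/\mathfrak a^\nu=\binom{\nu+r+j-1}{r+j}\ge\frac{\nu^{\,r+j}}{(r+j)!}.$$
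For large $\nu$ the two estimates contradict each other. This proves Proposition 3. ∎

## 5. Proof of Theorem B

(1) If $f|U_Q=f_1|V_Q$, write $f=f_++f_-$ as in Lemma 2(b). Both summands are degenerate by Proposition 3, and hence so is $f$.

(2) By (S1) and induction, it suffices to treat one basic class $C$ at a prime $Q$. Suppose the restriction of $f$ to $C$ is degenerate. Choose a nonempty finite list of integers $t_i$ whose square classes contain its positive support.

Since $f$ is nondegenerate, there is $n_0>0$ outside these square classes such that $a(n_0)\ne0$ and $v_p(n_0)$ is odd for some prime $p\nmid N\ell$. Choose distinct primes $p_i\nmid N\ell Qn_0t_i$ with $\left(\frac{n_0t_i}{p_i}\right)=-1$. Let $f'$ be the restriction of $f$ to $n\equiv n_0\pmod{\prod p_i}$.

The level of $f'$ is prime to $p$ and to $Q$. By Lemma 1, $f'$ is nondegenerate. But $f'$ vanishes on $C$, which contradicts Lemma 2(a) and part (1). ∎

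## 6. Proof of Theorem A

The following lemma handles the condition at $\ell$ itself. It is a filtration argument of the kind used in [KO, AB].

**Lemma 4.** *Let $\ell\ge13$. Let $F=\sum c(m)q^m\ne0$ be the reduction of a cusp form of weight $\ell/2-1$ and level prime to $\ell$. Then for each $\epsilon\in\{0,1,-1\}$ there is $m$ with $\left(\frac m\ell\right)=\epsilon$ and $c(m)\ne0$.*

*Proof.* Let $\operatorname{fil}\phi$ denote the filtration of an integral weight form $\phi$ modulo $\ell$. It is congruent to the weight modulo $\ell-1$. We have $\operatorname{fil}\Theta\phi\le\operatorname{fil}\phi+\ell+1$, with equality exactly when $\ell\nmid\operatorname{fil}\phi$ [Ka]. Since the Hasse invariant has simple zeros and $\theta$ vanishes only at cusps, we also have $\operatorname{fil}\phi^2=2\operatorname{fil}\phi$ and $\operatorname{fil}(\theta^2\phi)=1+\operatorname{fil}\phi$.

Put $g=\theta^\ell F$, so that $\Theta^ig=\theta^\ell\Theta^iF$. Then $\operatorname{fil}g=\ell-1$ and $\operatorname{fil}\Theta g=2\ell$. Consequently
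$$\operatorname{fil}\Theta^2g\in\{4,\ \ell+3,\ 2\ell+2\}.$$
The identity $(\Theta^2g)^2=\theta^{2\ell}(\Theta^2F)^2$ gives $2\operatorname{fil}\Theta^2g\ge\ell$, which excludes the value $4$.

The remaining values are $3$ and $2$ modulo $\ell$. So each of the next $\ell-3$ applications of $\Theta$ raises the filtration by $\ell+1$. Thus $\operatorname{fil}\Theta^ig>2\ell$ for $3\le i\le\ell-1$.

It follows that $\Theta^{\ell-1}F\ne F$ and $\Theta^{(\ell+1)/2}F\ne\pm\Theta F$. The first inequality gives the case $\epsilon=0$, and the second gives the cases $\epsilon=\pm1$. ∎

Put $\mathfrak p(n)=p\big(\frac{n+1}{24}\big)$, which is zero unless $n\equiv23\pmod{24}$. We use the following published results.

**(P1)** [R1, R2] If (1) holds for a prime $\ell$, then $\ell\ge5$, $\ell\mid A$ and $\left(\frac{1-24B}\ell\right)\in\{0,-1\}$.

**(P2)** [R1, Theorem 5.4] If (1) holds for $B$, then it holds for every $B'$ with $24B'-1\equiv u^2(24B-1)\pmod A$, where $(u,6A)=1$.

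**(P3)** [ABR, §§1–2] Modulo $\ell$, the series
$$f=\sum_{(-n/\ell)=-1}\mathfrak p(n)q^n,\qquad F=\sum_m\mathfrak p(\ell m)q^m$$
are reductions of cusp forms on $\Gamma_1(576)$, of weights $\ell^2/2-1$ and $\ell/2-1$ respectively. We have $f\ne0$ by [KO], and $F\ne0$ for $\ell\ge13$ by [AB].

Assume (1), and put $b=24B-1$. For each prime $Q\ge5$ dividing $A$, let $C_Q$ be the basic class at $Q$ containing $b$. All integers congruent to $23$ modulo $24$ lie in one square class of $\mathbb Z_2^\times\times\mathbb Z_3^\times$. Since $Q^3\nmid A$, (P2) and Hensel's lemma give
$$\mathfrak p(n)\equiv0\pmod\ell\quad\text{if, for each such }Q,\ n\text{ lies in a unit square multiple of }C_Q.\tag{12}$$
By (P1), there are two cases.

*Case $\left(\frac{-b}\ell\right)=-1$.* Every exponent of $f$ is a nonsquare prime to $6\ell$. So $f$ is nondegenerate by Lemma 1. Theorem B(2) gives an exponent $n$ with nonzero coefficient that lies in $C_Q$ for all $Q\ne\ell$. Since $\left(\frac{-n}\ell\right)=-1$, this contradicts (12).

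*Case $\ell\mid b$.* We must exclude $\ell\ge13$. By Lemma 4, $F$ has a nonzero coefficient at some $m$ with $\left(\frac m\ell\right)=-1$. This $m$ is a nonsquare prime to $6\ell$, so $F$ is nondegenerate by Lemma 1.

Restrict $F$ to those $m$ with $\ell m\in C_Q$ for all $Q\ne\ell$. The result is nonzero by Theorem B(2). By (S1), it is the reduction of a cusp form of weight $\ell/2-1$ and level prime to $\ell$. Lemma 4 gives it a nonzero coefficient with $\left(\frac m\ell\right)=\left(\frac{b/\ell}\ell\right)$. Then $n=\ell m$ contradicts (12). ∎

## 7. Proof of Theorem C

Write $S=S_+\cup S_-\cup S_0$. We may assume $\ell\in S$, by adding it to $S_+$ if necessary. Each splitting condition at a prime $Q\ne\ell$ can be imposed by a basic class.

Two operations preserve the level of a half-integral weight form $f\in\mathbb F_\ell[[q]]$, although they change its weight.

The first is restriction to $\left(\frac n\ell\right)=\pm1$, which is given by $\frac12(\Theta^{\ell-1}\pm\Theta^{(\ell-1)/2})$.

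The second is $U_\ell$. Indeed, $(f|U_\ell)\theta=(f\theta^\ell)|T_\ell$ is a form of integral weight and the same level. The quotient $f|U_\ell$ has no poles, because its $\ell$th power $f-\Theta^{\ell-1}f$ has none. It therefore lifts to characteristic zero, as in (S2).

**(1)** Choose distinct odd primes $p_1,p_2\equiv2\pmod\ell$ outside $S$. Wiles's theorem, as stated in §1, applies to the three primes $\ell,p_1,p_2$. It gives a fundamental discriminant $D_0<0$, with class number prime to $\ell$, whose field has the prescribed behaviour at $\ell$, is inert at $p_1$, and is ramified at $p_2$.

Let $H(n)$ be the Hurwitz class number. The nonholomorphic part of Zagier's Eisenstein series [Z] is supported on the exponents $-x^2$. Hence
$$f=\sum_{(-n/p_1)=-1}H(n)q^n$$
is a holomorphic form of weight $3/2$ and level $4p_1^2$. Its coefficients are $\ell$-integral.

If $\ell\nmid D_0$, restrict $f$ to $\left(\frac{-n}\ell\right)=\left(\frac{D_0}\ell\right)$. If $\ell\mid D_0$, take $\Theta^{\ell-1}(f|U_\ell)$. The resulting form has a nonzero coefficient at $|D_0|$ or $|D_0|/\ell$ respectively. This index is exactly divisible by $p_2$, so the form is nondegenerate by Lemma 1.

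Theorem B(2) now gives infinitely many square classes of $n$ such that $\ell\nmid H(n)$ and $\mathbb Q(\sqrt{-n})$ has type $S$. Up to factors of $2$ and $3$, $H(n)$ is an integer multiple of the class number of $\mathbb Q(\sqrt{-n})$. This proves (1).

**(2)** Cohen's Eisenstein series [Co] of weight $\ell-\frac12$ and level $4$ is supported on $0$ and the integers $Dx^2$, where $D\geq1$ is a fundamental discriminant. Its coefficient at $Dx^2$ is an integer multiple of $L(2-\ell,\chi_D)$, and equals this value when $x=1$.

For $D>1$, this value is $\ell$-integral and is congruent modulo $\ell$ to
$$L_\ell(1,\chi_D)=\Big(1-\frac{\chi_D(\ell)}\ell\Big)\frac{2h_D\log_\ell\epsilon_D}{\sqrt D},$$
where $h_D$ is the class number and $\epsilon_D$ is the fundamental unit [Was, Chapter 5]. If $\ell$ splits, then $\ell$ divides $\log_\ell\epsilon_D$. In that case the value is a unit exactly when $\ell\nmid h_D$ and $v_\ell(\log_\ell\epsilon_D)=1$.

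As in Byeon's approach [By], we start from an explicit field. Let $D_0$ be the discriminant of $\mathbb Q(\sqrt{\ell^2+4})$. It is odd, and $\ell$ splits in this field. We have $h_{D_0}\le\sqrt{D_0}/2<\ell$ by [Le]. The unit $u=(\ell+\sqrt{\ell^2+4})/2$ satisfies $u^2=1+\ell u$, so $v_\ell(\log_\ell\epsilon_{D_0})=1$. Hence the coefficient at $D_0$ is a unit.

Choose an odd prime $p_1\notin S$ with $\left(\frac{D_0}{p_1}\right)=-1$. Restrict Cohen's series to $\left(\frac n{p_1}\right)=-1$, which makes it $\ell$-integral. Then restrict its reduction to $\left(\frac n\ell\right)=1$. The result has level $4p_1^2$ and a nonzero coefficient at the squarefree integer $D_0>1$, which is prime to $2p_1\ell$. It is therefore nondegenerate by Lemma 1, and Theorem B(2) completes the proof. ∎
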